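\documentclass[12pt]{amsart}

\usepackage{amssymb, amsmath, amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{que}{Question}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\def\rank{\operatorname{rank}}
\def\Map{\operatorname{Map}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Sp{\mathbb{S}}
\def\CP{\mathbb{CP}}
\def\A{\mathcal{A}}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title{Homotopically non-trivial maps of bounded rank}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Motivated by questions of Gromov, Guth and Wenger-Young, we ask how small the rank of a homotopically non-trivial map can be. We show that the answer does not grow with the dimension of the target. For every $m\geq 3$, a Lipschitz map from a closed manifold to $\mathbb{S}^m$ whose derivative has rank at most two is homotopically trivial, while there are non-trivial maps of rank at most three with any prescribed finite smoothness. When the domain is required to be a sphere, rank four suffices for every $m$. The proof combines a self-similar construction with unstable localization theory.
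\end{abstract}

\maketitle

\section{introduction}

Let $f:M^n\to N^m$ be a map between closed Riemannian manifolds, and let $\lambda_1\geq\lambda_2\geq\dots$ be the singular values of $df$. A basic problem is to decide which pointwise contracting conditions on $df$ force $f$ to be homotopically trivial. Gromov \cite{Gromov1996} posed it for the $k$-dilation $\|\Lambda^k df\|_\infty=\sup_M\lambda_1\cdots\lambda_k$, which measures how much $f$ can stretch $k$-dimensional volume.

Conditions on $\lambda_1$ and $\lambda_2$ can be studied by parabolic methods. Tsui-Wang \cite{TsuiWang} used the mean curvature flow to show that a map between unit spheres of dimension at least two with $\lambda_1\lambda_2<1$ is homotopically trivial; see \cite{TsaiTsuiWang} for other curvature conditions. Lee-Wan \cite{LeeWan} used the harmonic map heat flow to obtain rigidity for maps with $\lambda_1^2+\lambda_2^2\leq 2$ into positively curved targets, assuming only a Ricci lower bound on the domain. For $k\geq 3$, smallness of the $k$-dilation is no longer enough. This led Guth \cite[Section 13.2]{Guth2013} to the strongest condition of this kind, namely $\Lambda^kdf\equiv 0$, or $\rank df<k$. A $C^\infty$ map of rank less than $m$ is not surjective by Sard's theorem, so the question concerns maps of finite smoothness. The following results are the closest to ours.

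\begin{thm}[Guth \cite{Guth2007,Guth2013}, Wenger-Young \cite{WengerYoung}, Goldstein-Haj\l asz-Pankka \cite{GHP}]\label{known}
The following hold for maps between unit spheres.
\begin{enumerate}
\item[(a)] There are non-zero classes in $\pi_n(\Sp^m)$, with $m$ arbitrarily large, which have representatives of arbitrarily small $3$-dilation.
\item[(b)] A $C^1$ map $\Sp^{m+1}\to\Sp^m$ of rank at most $m/2$ is homotopically trivial. So is a Lipschitz map $\Sp^4\to\Sp^3$ of rank at most $2$.
\item[(c)] For $m\geq4$, there is a homotopically non-trivial $C^1$ map $\Sp^{m+1}\to\Sp^m$ of rank at most $m-1$.
\end{enumerate}
\end{thm}

Here and below, a bound on the rank is meant everywhere for $C^1$ maps and almost everywhere for Lipschitz maps. To our knowledge, $m-1$ is the lowest rank of a non-trivial map to $\Sp^m$ in the literature. Wenger-Young \cite{WengerYoung} asked whether the other results of Guth on small dilation have counterparts for maps of low rank.

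In this work, we find the exact threshold when the dimension of the domain is unrestricted. We call $f:M\to N$ \emph{essential} if every map homotopic to $f$ is surjective. For $N=\Sp^m$, this means that $f$ is homotopically non-trivial.

\begin{thm}\label{intro-main}
Let $N^m$ be a closed connected manifold with $m\geq 3$.
\begin{enumerate}
\item[(I)] A Lipschitz map from a closed manifold to $N$ with $\rank df\leq 2$ is never essential.
\item[(II)] For every integer $s\geq1$, there are a closed connected manifold $M$ and an essential $C^s$ map $f:M\to N$ with $\rank df\leq 3$.
\end{enumerate}
\end{thm}

Our second result treats maps between spheres. For an odd prime $p$ and $m\geq 3$, let
$$\alpha_t\in\pi_{m+2t(p-1)-1}(\Sp^m),\qquad t\geq 1,$$
be the non-zero classes constructed by Adams \cite{Adams}. We recall their definition in Section~\ref{Sec: proofs}.

\begin{thm}\label{intro-thm2}
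Let $p$ be an odd prime, $m\geq3$ and $s\geq 1$.
\begin{enumerate}
\item[(I)] For all sufficiently large $t$, the class $\alpha_t$ has a $C^s$ representative with $\rank df\leq4$. In particular, there are homotopically non-trivial $C^s$ maps $\Sp^n\to\Sp^m$ of rank at most $4$ for infinitely many $n$.
\item[(II)] If $m\geq8$, then no $\alpha_t$ has a Lipschitz representative with $\rank df\leq3$.
\end{enumerate}
\end{thm}

\begin{rem}
By Theorem~\ref{intro-main}(I), none of the examples in Theorem~\ref{known}(a) can be improved to have zero $3$-dilation. By Theorem~\ref{intro-thm2}(I), the same phenomenon does occur with zero $5$-dilation. The domains are necessarily large: if the rank is less than $m$, Sard's theorem forces $n\geq m+s$. Our proof gives no explicit upper bound for $n$.
\end{rem}

The examples do not come from a flow. Their analytic ingredient is the self-similar construction of Kaufman \cite{Kaufman}, in the form given by Wenger-Young \cite{WengerYoung} and made $C^1$ in \cite{GHP}. It fills a map into the boundary of a cube by small copies of the filling itself. This requires the map to satisfy a distributive law under subdivision of the cube, and it lowers the rank by one.

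To lower the rank from $m$ to a constant, we replace every cube of dimension greater than $r$ by an infinite complex. We enforce the distributive law in each dimension by passing to the homotopy fibre of its obstruction. A theorem of Bousfield and Dror Farjoun-Smith shows that this only introduces spaces built from Eilenberg-MacLane spaces. For $r=3$, such spaces have no non-trivial maps to a finite Moore space, by Miller's solution of the Sullivan conjecture. For $r=4$, they have no $v_1$-periodic homotopy.

The idea of replacing cells by Eilenberg-MacLane spaces comes from the Edwards-Walsh complexes of cohomological dimension theory \cite{Walsh}. Dranishnikov \cite{Dranishnikov} combined it with $K$-theory, and Dydak-Walsh \cite{DydakWalsh} with Miller's theorem, to construct infinite-dimensional compacta of finite cohomological dimension. What is new here is a replacement that is compatible with subdivision. This is what produces differentiable maps on finite-dimensional manifolds.

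For maps between spheres, the two theorems leave one case undecided.

\begin{que}
Is there, for every $m$, a homotopically non-trivial Lipschitz map $\Sp^n\to\Sp^m$ of rank at most $3$ for some $n$?
\end{que}

\section{Acyclic spaces and a distributive law}\label{Sec: acyclic}

In this section, we prove the homotopy theoretic statements needed for the construction. Spaces are replaced by CW complexes when necessary. We write $X\la i\ra$ for the $i$-connected cover of $X$, so that $\pi_l(X\la i\ra)$ is zero for $l\leq i$ and equals $\pi_l(X)$ for $l>i$.

Let $A$ be a connected pointed CW complex. A space $Z$ is \emph{$A$-null} if the inclusion of the constant maps $Z\to\Map(A,Z)$ is a weak equivalence. A map $X\to Y$ is an \emph{$A$-equivalence} if $\Map(Y,Z)\to\Map(X,Z)$ is a weak equivalence for every $A$-null $Z$. A space is \emph{$A$-acyclic} if its map to a point is an $A$-equivalence. We use the following facts. Parts (a)--(c) are basic properties of nullification \cite{Bousfield1994,Farjoun}. Part (d) is due to Bousfield \cite{Bousfield1994} and Dror Farjoun-Smith \cite{FarjounSmith}; see also \cite[Chapter 4]{Farjoun}.

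\begin{thm}\label{thm:standard}
Let $X$ be a connected pointed space.
\begin{enumerate}
\item[(a)] The $A$-equivalences have the two-out-of-three property and are closed under homotopy colimits and homotopy cobase change. A map with $A$-acyclic homotopy fibres is an $A$-equivalence. The suspension of an $A$-equivalence is a $\Sigma A$-equivalence.
\item[(b)] $X$ is $\Sigma A$-acyclic if and only if $\Omega X$ is $A$-acyclic.
\item[(c)] There is an $A$-equivalence $X\to P_AX$ to an $A$-null space, and its homotopy fibre is $A$-acyclic. If $A$ is $i$-connected, this map is an isomorphism on $\pi_l$ for $l\leq i$.
\item[(d)] If $X$ is $\Sigma A$-acyclic, then $P_{\Sigma^2A}X$ is weakly equivalent to a product of Eilenberg-MacLane spaces.
\end{enumerate}
\end{thm}

Fix an integer $r\geq3$ and put
$$W=K(\Z,r-1).$$
For $c\geq0$, let $\A_c$ be the class of $\Sigma^cW$-acyclic spaces. Then $\A_{c+1}\subset\A_c$, and the spaces in $\A_c$ are $(r-2+c)$-connected by (c). If the fibres of a fibration lie in $\A_c$, then by (a) the total space lies in $\A_c$ if and only if the base does.

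\begin{lma}\label{lma:covers}
The classes $\A_c$ have the following properties.
\begin{enumerate}
\item[(i)] An $(r-2+c)$-connected space with finitely many non-zero homotopy groups lies in $\A_c$.
\item[(ii)] If $c\geq1$ and $F\in\A_c$, then $F\la r-1+c\ra\in\A_{c+1}$.
\end{enumerate}
\end{lma}
\begin{proof}
If $\pi$ is free abelian, then $K(\pi,r-1)$ is a filtered homotopy colimit of finite products of copies of $W$, and so lies in $\A_0$. For any abelian group $\pi$, a free resolution $0\to\pi''\to\pi'\to\pi\to0$ gives a fibration
$$K(\pi'',r-1)\to K(\pi',r-1)\to K(\pi,r-1),$$
so again $K(\pi,r-1)\in\A_0$. By Theorem~\ref{thm:standard}(b), $K(\pi,i)\in\A_c$ whenever $i\geq r-1+c$. Now (i) follows by induction on the Postnikov tower.

For (ii), let $Y=P_{\Sigma^{c+1}W}F$. By Theorem~\ref{thm:standard}(d), each $K(\pi_iY,i)$ is a retract of $Y$, and hence is $\Sigma^{c+1}W$-null. For $i\geq r+c$ it also lies in $\A_{c+1}$ by (i), so it is contractible. On the other hand, $F\to Y$ is an isomorphism on $\pi_i$ for $i\leq r-1+c$. Its homotopy fibre is therefore $F\la r-1+c\ra$, and Theorem~\ref{thm:standard}(c) applies.
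\end{proof}

The next proposition is the key step. All spaces in it are simply connected, so we need not distinguish free and based homotopy classes. We write the group operation of $[\Sigma T,B']$ additively, although it need not be commutative.

\begin{prop}\label{prop:distributive}
Let $j\geq r+1$. Let $\varphi:B\to\Sp^{j-1}$ and $\varphi':B'\to K'$ be maps between simply connected countable complexes, with homotopy fibres in $\A_1$. If $j=r+1$, assume that both are homotopy equivalences. Suppose that maps $u_i:B\to B'$ and $w_i:\Sp^{j-1}\to K'$, $0\leq i\leq J$, satisfy
$$\varphi'u_i\simeq w_i\varphi,\qquad [w_0]=[w_1]+\dots+[w_J]\quad\text{in }\pi_{j-1}(K').$$
Then there are a countable $(r-2)$-connected CW complex $T$ and a $\Sigma W$-equivalence $g:\Sigma T\to B$ such that
\begin{equation}\label{eqn:distributive}
[u_0g]=[u_1g]+\dots+[u_Jg]\quad\text{in }[\Sigma T,B'].
\end{equation}
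\end{prop}
\begin{proof}
If $j=r+1$, we take $T=\Sp^{r-1}$ and let $g$ be a homotopy inverse of $\varphi$. Assume now that $j\geq r+2$, and let $F,F'$ be the homotopy fibres of $\varphi,\varphi'$.

We first map a suspension to $B$. Let $\tilde F$ be the homotopy fibre of $B\la r\ra\to\Sp^{j-1}$. Both spaces are $r$-connected, so $\tilde F$ is $(r-1)$-connected. By the five lemma, $\tilde F\to F$ is an isomorphism on $\pi_i$ for $i>r$. Hence there is a fibration
$$F\la r\ra\to\tilde F\to K(\pi_r\tilde F,r),$$
and $\tilde F\in\A_1$ by Lemma~\ref{lma:covers}.

Let $T_1$ be the homotopy pull-back of
$$\Sp^{j-2}\longrightarrow\Omega\Sp^{j-1}\longleftarrow\Omega(B\la r\ra),$$
where the left map is adjoint to the identity. The projection $\epsilon:T_1\to\Sp^{j-2}$ has fibre $\Omega\tilde F\in\A_0$, so it is a $W$-equivalence. The other projection has $(r-1)$-connected target. Its fibre is $(2j-6)$-connected by the Freudenthal theorem, and $2j-6\geq r-1$. Thus $T_1$ is $(r-1)$-connected. The adjoint of this second projection gives a map $g_1:\Sigma T_1\to B$ with $\varphi g_1\simeq\Sigma\epsilon$.

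We next remove the obstruction
$$\delta=-[u_0g_1]+[u_1g_1]+\dots+[u_Jg_1]\in[\Sigma T_1,B'].$$
Precomposition with the suspension $\Sigma\epsilon$ is a homomorphism, so
$$\varphi'_*\delta=(\Sigma\epsilon)^*\big(-[w_0]+[w_1]+\dots+[w_J]\big)=0.$$
Therefore the adjoint $T_1\to\Omega B'$ of $\delta$ lifts to $\Omega F'$. Since $T_1$ is $(r-1)$-connected, it lifts further to a map
$$T_1\longrightarrow(\Omega F')\la r-1\ra=\Omega(F'\la r\ra).$$
Let $T$ be the homotopy fibre of this map, and let $g$ be the composite $\Sigma T\to\Sigma T_1\to B$. The pull-back of $\delta$ to $\Sigma T$ vanishes, which is \eqref{eqn:distributive}.

The fibre of $T\to T_1$ is $\Omega^2(F'\la r\ra)$. It lies in $\A_0$, because $F'\la r\ra\in\A_2$ by Lemma~\ref{lma:covers}(ii). Hence $T$ is $(r-2)$-connected and $T\to\Sp^{j-2}$ is a $W$-equivalence. Its suspension is homotopic to $\varphi g$. Thus $\varphi g$ and $\varphi$ are $\Sigma W$-equivalences, and so is $g$. Finally, all the spaces above have countable homotopy groups, so $T$ has a countable CW model.
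\end{proof}

We close the section with a local-to-global statement. From now on, a \emph{cube} is a closed face, of any dimension, of the unit grid in $\R^q$. A \emph{cubical complex} is a union of cubes.

\begin{lma}\label{lma:gluing}
Let $K$ be a finite connected cubical complex. Let $G$ be a cell complex which is a union of subcomplexes $G(\sigma)\in\A_1$, indexed by the cubes $\sigma\subset K$, with $G(\sigma)\cap G(\sigma')=G(\sigma\cap\sigma')$ and $G(\emptyset)=\emptyset$. If $\varphi:G\to K$ maps each $G(\sigma)$ into $\sigma$, then the homotopy fibre of $\varphi$ lies in $\A_1$.
\end{lma}
\begin{proof}
Let $E\to K$ be the path fibration, so that $\varphi^*E$ is the homotopy fibre. The map $\varphi^*E\to E$ is the homotopy colimit, over the cubes of $K$, of the maps $\varphi^*E|_{G(\sigma)}\to E|_\sigma$. Since $\sigma$ is contractible, each of these is equivalent to the projection $G(\sigma)\times\Omega K\to\Omega K$, which is a $\Sigma W$-equivalence. Hence $\varphi^*E\to E$ is a $\Sigma W$-equivalence, and $E$ is contractible.
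\end{proof}

\section{Self-similar resolution}\label{Sec: resolution}

In this section, we prove the following theorem, from which both existence results will follow. We keep the notation $W=K(\Z,r-1)$ and $\A_c$.

\begin{thm}\label{thm:resolution}
Let $r\geq3$ and $s\geq1$, and let $K\subset\R^q$ be a finite connected cubical complex. There are a countable cell complex $G(K)$ and a map $\varphi:G(K)\to K$ such that
\begin{enumerate}
\item[(i)] the homotopy fibre of $\varphi$ lies in $\A_1$;
\item[(ii)] every map from a closed manifold $M$ to $G(K)$ is homotopic to a map $\psi$ for which $\varphi\psi:M\to\R^q$ is of class $C^s$ and has rank at most $r$.
\end{enumerate}
\end{thm}

We need a notion of smoothness for maps into cell complexes. Let $X$ be obtained from a cubical complex $X_0\subset\R^q$ by attaching cells $e$ in a well-ordered succession, with characteristic maps $\Phi_e:D^a\to X$ defined on closed unit discs. A map from a manifold without boundary to $X$ is \emph{smooth} if, near each point, it has one of the following two forms:
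\begin{itemize}
\item a $C^\infty$ map to $\R^q$ with values in $X_0$;
\item a $C^\infty$ map to some $\R^a$ with values in $D^a$, followed by some $\Phi_e$.
\end{itemize}
We call $X$ a \emph{smooth complex} if each attaching map is a smooth map to the union of the preceding cells. A smooth map with values in a subcomplex is then smooth as a map to that subcomplex. Indeed, a local factorization through a cell outside the subcomplex passes through the attaching map of that cell. A map between smooth complexes is \emph{smooth} if composition with it preserves smooth maps.

For each $a$, fix a $C^\infty$ map $\kappa:D^a\to D^a$ which moves points outward along rays, with
$$\kappa(x)=x\quad\text{for }|x|\leq\tfrac12,\qquad \kappa(x)=x/|x|\quad\text{for }|x|\geq\tfrac23.$$

\begin{lma}\label{lma:smoothing}
Let $\psi:Q\to X$ be a continuous map from a manifold without boundary to a smooth complex. Suppose that $\psi$ is smooth outside a compact set $C$, and let $V$ be a neighbourhood of $C$. Then $\psi$ is homotopic to a smooth map by a homotopy with compact support in $V$.
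\end{lma}
\begin{proof}
Shrinking $V$, we may assume that $Q=V$ and that $X$ is finite. We use induction on the number of attached cells.

Suppose first that $X=X_0$. Choose a smooth non-decreasing function $\chi:\R\to\R$ which equals $i$ on $[i-\frac14,i+\frac14]$ for each $i\in\Z$. Let $\chi_t:\R^q\to\R^q$ apply $(1-t)\,\mathrm{id}+t\chi$ to every coordinate. Each $\chi_t$, $0\leq t\leq1$, preserves every cube, and $\chi_1$ maps the $\frac14$-neighbourhood of a cube into that cube.

Take a compactly supported cut-off function $\eta$ which equals $1$ on a neighbourhood $V'$ of $C$. Take a $C^\infty$ map $\psi':Q\to\R^q$ with $|\psi'-\psi|<\frac14$ and $\psi'=\psi$ outside $V'$. Then $x\mapsto\chi_{\eta(x)}(\psi'(x))$ is smooth with values in $X_0$. It is joined to $\psi$ in $X_0$ by the homotopies $\chi_{t\eta}(\psi)$ and $\chi_\eta((1-t)\psi+t\psi')$.

Now let $e$ be the last cell of $X$. On the preimage of the open cell, we regard $\psi$ as a map to the open unit ball. By mollifying with a cut-off supported in this preimage, we make $\psi$ smooth near $C\cap\{|\psi|\leq0.9\}$. We can do this while moving $\psi$ by less than $0.1$ and keeping it smooth outside $C$. The new map is smooth outside a compact set $C'$ whose image misses $\Phi_e(\{|x|\leq0.8\})$.

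The maps $\kappa_t=(1-t)\,\mathrm{id}+t\kappa$ fix $\partial D^a$, so they define self-maps of $X$ which are the identity outside $e$. Let $\eta$ be a compactly supported cut-off function which equals $1$ near $C'$. The map $x\mapsto\kappa_{\eta(x)}(\psi(x))$ is still smooth outside $C'$, and it sends a neighbourhood of $C'$ into $X\setminus e$. We apply the induction hypothesis on this neighbourhood.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:resolution}]
Put $L=2\cdot10^s$. For each $j\geq r$, we construct a smooth complex $G_j$ by attaching countably many cells to the $r$-skeleton of the grid. The group $\Z^q$ will act on $G_j$ by maps $\tau_z$ which extend the translations and permute the characteristic maps. We require the following.
\begin{enumerate}
\item[(1)] $G_j$ is the union of subcomplexes $G(\sigma)\in\A_1$, indexed by the cubes of dimension at most $j$, with $G(\sigma)=\sigma$ when $\dim\sigma\leq r$, and
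$$G(\sigma)\cap G(\sigma')=G(\sigma\cap\sigma'),\qquad\tau_zG(\sigma)=G(\sigma+z).$$
For a cubical complex $K$ of dimension at most $j$, we write $G(K)=\bigcup_{\sigma\subset K}G(\sigma)$.
\item[(2)] There is a map $\varphi:G_j\to\R^q$, equal to the inclusion on the $r$-skeleton, with $\varphi\tau_z=\varphi+z$ and $\varphi(G(\sigma))\subset\sigma$. Each $\varphi\Phi_e$ is of class $C^s$, has rank at most $r$, and is constant along rays for $|x|\geq\frac12$.
\item[(3)] There is a smooth map $\rho:G_j\to G_j$ with
$$\rho\tau_z=\tau_{Lz}\rho,\qquad\rho(G(\sigma))\subset G(L\sigma),\qquad\varphi\rho=L\varphi.$$
\end{enumerate}

A $C^\infty$ map with values in the $r$-skeleton has rank at most $r$. Hence (2) implies that
\begin{equation}\label{eqn:rank}
\varphi\psi\text{ is }C^s\text{ and has rank at most }r\text{ for every smooth map }\psi\text{ to }G_j.
\end{equation}
Once $j\geq q$, part (i) follows from Lemma~\ref{lma:gluing}, and part (ii) from Lemma~\ref{lma:smoothing} and \eqref{eqn:rank}.

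For $j=r$, we take the $r$-skeleton with $\rho(x)=Lx$. Suppose that $G_{j-1}$ has been constructed, where $r<j\leq q$. It suffices to treat one $j$-cube $\sigma$ in each translation class, and to extend the construction by equivariance. The set $L\sigma$ is the union of $J=L^j$ cubes $\sigma+z_i$. We write $\tau_i=\tau_{z_i}$.

\medskip
\emph{Step 1: the complex $G(\sigma)$.} Let $K'$ be the $(j-1)$-skeleton of $L\sigma$, and put
$$B=G(\partial\sigma),\qquad B'=G(K').$$
By Lemma~\ref{lma:gluing}, the maps $\varphi:B\to\partial\sigma$ and $\varphi:B'\to K'$ have homotopy fibres in $\A_1$. In particular, $B$ and $B'$ are simply connected. If $j=r+1$, both maps are the identity.

The maps $\rho,\tau_1,\dots,\tau_J:B\to B'$ cover the maps $w_0(x)=Lx$ and $w_i(x)=x+z_i$ from $\partial\sigma$ to $K'$. The relation $[w_0]=\sum_{i\geq1}[w_i]$ holds in $H_{j-1}(K')$, and hence in $\pi_{j-1}(K')$, since $K'$ is $(j-2)$-connected. Proposition~\ref{prop:distributive} gives a $\Sigma W$-equivalence $g:\Sigma T\to B$ with
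\begin{equation}\label{eqn:subdivision}
[\rho g]=[\tau_1g]+\dots+[\tau_Jg]\quad\text{in }[\Sigma T,B'].
\end{equation}

Attach to $T$ countably many cells of dimension greater than $J$, so as to kill $\pi_i$ for all $i\geq J$. The resulting complex $T^+$ lies in $\A_0$ by Lemma~\ref{lma:covers}(i), so $\Sigma T^+\in\A_1$. Set
$$X=B\cup_g\Sigma T^+.$$
The natural map $g^+:\Sigma T^+\to X$ is a cobase change of $g$, and so is a $\Sigma W$-equivalence. Hence $X\in\A_1$.

The space $X$ is obtained from $B$ by attaching cells of dimension greater than $J$. Let $X^a$ be the union of $B$ and the new cells of dimension at most $a$. Using Lemma~\ref{lma:smoothing}, we replace the attaching maps by smooth ones, in order of dimension. This changes $X$ by a filtration-preserving homotopy equivalence relative to $B$ which matches the cells. We keep the notation $X$ and $g^+$, and define $G(\sigma)=X$. Attaching its translates gives (1). We put
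$$Y=G(L\sigma)=B'\cup\bigcup_i\tau_iX,\qquad Y^a=B'\cup\bigcup_i\tau_iX^a.$$
All the spaces $Y^a$ are simply connected.

\medskip
\emph{Step 2: a continuous extension of $\rho$.} Use the suspension coordinate to form the sum $\tau_1g^++\dots+\tau_Jg^+:\Sigma T^+\to Y$, after moving base points along paths in $B'$. By \eqref{eqn:subdivision}, its restriction to $\Sigma T$ is homotopic in $B'$ to $\rho g$. Extend this homotopy over $\Sigma T^+$ cell by cell. The resulting map and $\rho|_B$ together define a map on $B\cup_g\Sigma T^+$, and hence an extension $\rho:X\to Y$ of $\rho|_B$. It satisfies $\rho(X^a)\subset Y^a$, and
\begin{equation}\label{eqn:chains}
\rho_*[e]=[\tau_1e]+\dots+[\tau_Je]\quad\text{in }H_a(Y^a,Y^{a-1})
\end{equation}
for every new cell $e$ of dimension $a$. These properties are unchanged by filtration-preserving homotopies of $\rho$.

We now modify $\rho$ and define $\varphi$ by induction on $a$. Assume that $\rho$ is smooth on $X^{a-1}$, and that $\varphi$ has been defined there so that (2) and (3) hold. By equivariance, $\varphi$ is also defined on $Y^{a-1}$. Let $e$ be a new cell of dimension $a$.

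\medskip
\emph{Step 3: a normal form for $\rho$ on $e$.} Since $a>J$, we can let $c_1,\dots,c_J\in\R^a$ be the first $J$ coordinate vectors multiplied by $\frac14$. The closed balls of radius $0.11$ about these points are disjoint and lie in $\{|x|<0.4\}$. Put
$$D_i=\{|x-c_i|\leq\tfrac1{10}\},\qquad U=D^a\setminus\bigcup_i\{|x-c_i|\leq\tfrac1{15}\}.$$
We claim that $\rho\Phi_e$ is homotopic in $Y^a$, relative to $\partial D^a$, to a map $h$ such that
\begin{enumerate}
\item[(a)] $h(x)=\rho\Phi_e(x/|x|)$ for $|x|\geq\frac12$;
\item[(b)] $h(c_i+\frac x{10})=\tau_i\Phi_e(\kappa(x))$ for $x\in D^a$ and $1\leq i\leq J$;
\item[(c)] $h$ maps $U$ into $Y^{a-1}$, and is smooth on the interior of $U$.
\end{enumerate}

Define a map on the balls $D_i$ by (b). The closure of their complement in $D^a$ retracts onto the union of the spheres $\partial D_i$ and arcs joining them. So the map extends to $h_0:D^a\to Y^a$ with $h_0(U)\subset Y^{a-1}$. By \eqref{eqn:chains} and the relative Hurewicz theorem, $h_0$ and $\rho\Phi_e$ are homotopic as maps of pairs $(D^a,\partial D^a)\to(Y^a,Y^{a-1})$.

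Compress $h_0$ into $\{|x|\leq0.42\}$ without changing it on $\{|x|\leq0.4\}$. Insert the homotopy of the boundary values in the annulus $0.42\leq|x|\leq0.45$, and extend constantly along rays. The result is homotopic to $\rho\Phi_e$ relative to $\partial D^a$. By a further homotopy in $Y^{a-1}$, supported near the balls $D_i$ and outside their interiors, we make it constant along the rays from $c_i$ for $\frac1{15}\leq|x-c_i|\leq0.11$. Its restriction to the interior of $U$ is then smooth outside a compact subset of $\{|x|<\frac12\}\setminus\bigcup_iD_i$. Lemma~\ref{lma:smoothing}, applied in $Y^{a-1}$, proves the claim.

We carry out this homotopy on every new $a$-cell, and extend it over the higher cells so as to preserve the filtration. Then $\rho\Phi_e=h$, and $\rho$ is smooth on $X^a$.

\medskip
\emph{Step 4: the map $\varphi$ on $e$.} Let $\mathcal U$ be the set of $C^s$ maps $u:D^a\to\sigma$ such that
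$$u(x)=\varphi\Phi_e(x/|x|)\quad\text{for }|x|\geq\tfrac12.$$
It is complete in the norm $\max_{|\beta|\leq s}\sup|\partial^\beta u|$. It is non-empty, because the boundary values are $C^s$ by \eqref{eqn:rank} and $\sigma$ is convex. For $u\in\mathcal U$, define $\Psi u$ by
\begin{equation}\label{eqn:selfsimilar}
\left\{
\begin{array}{ll}
\Psi u=L^{-1}\varphi h&\text{on }U,\\[2pt]
\Psi u(c_i+\frac x{10})=L^{-1}\big(u(x)+z_i\big)&\text{for }x\in D^a.
\end{array}
\right.
\end{equation}
By (b), the two formulas agree on $U\cap D_i$, which corresponds to $|x|>\frac23$. Hence $\Psi u$ is $C^s$, by (c) and \eqref{eqn:rank}. It takes values in $L^{-1}(L\sigma)=\sigma$. It has the prescribed values for $|x|\geq\frac12$, by (a) and the identity $\varphi\rho=L\varphi$ on $X^{a-1}$. Thus $\Psi$ maps $\mathcal U$ to itself. Moreover,
$$\|\Psi u-\Psi u'\|_{C^s}\leq\frac{10^s}{L}\|u-u'\|_{C^s}=\frac12\|u-u'\|_{C^s}.$$
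Let $u$ be the fixed point of $\Psi$, and define $\varphi\Phi_e=u$.

By \eqref{eqn:rank}, $\Lambda^{r+1}du=0$ on $U$. The second line of \eqref{eqn:selfsimilar} then gives
$$\sup_{D^a}|\Lambda^{r+1}du|\leq\Big(\frac{10}{L}\Big)^{r+1}\sup_{D^a}|\Lambda^{r+1}du|.$$
Hence $u$ has rank at most $r$ everywhere, and (2) holds on $e$. Finally, $u\kappa=u$, so (b) and \eqref{eqn:selfsimilar} give $\varphi h=Lu$ on all of $D^a$. This is the identity $\varphi\rho=L\varphi$ on $e$. Both inductions are now complete.
\end{proof}

\section{Existence and rigidity}\label{Sec: proofs}

In this section, we prove Theorems~\ref{intro-main} and \ref{intro-thm2}, starting with the existence statements. Embed the closed connected manifold $N$ in some $\R^q$, and let $K$ be the union of the cubes which meet $N$. After rescaling the embedding, $K$ lies in a tubular neighbourhood of $N$, with smooth retraction $\Pi$. By Theorem~\ref{thm:resolution}, any map from a closed manifold to $N$ which factors up to homotopy through $\Pi\varphi:G(K)\to N$ is homotopic to a $C^s$ map of rank at most $r$.

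\begin{proof}[Proof of Theorem~\ref{intro-main}(II)]
Take $r=3$, so that $W=\CP^\infty$. Let $Z=\Sp^m\cup_2e^{m+1}$ be the mod $2$ Moore space. It is simply connected, and its homotopy groups are finite $2$-groups.

Miller's theorem \cite[Theorem A]{Miller1984} states that the space of based maps from the classifying space of a locally finite group to a finite-dimensional complex is weakly contractible. The inclusion $\Z/2^\infty\subset\Sp^1$ induces a map $B\Z/2^\infty\to\CP^\infty$ which is an isomorphism on mod $2$ homology. This map therefore induces a weak equivalence on spaces of maps to $Z$. It follows that $Z$ is $W$-null, and hence $\Sigma W$-null. By Theorem~\ref{thm:resolution}(i),
$$\varphi^*:[K,Z]\longrightarrow[G(K),Z]$$
is a bijection.

Let $b:N\to\Sp^m\subset Z$ collapse the complement of a small ball. It is non-zero on mod $2$ homology. Since $\Pi$ is a retraction, $b\Pi:K\to Z$ is not null-homotopic, and so neither is $b\Pi\varphi$.

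Write $G(K)$ as an increasing union of finite connected subcomplexes $X_i$. The groups $[\Sigma X_i,Z]$ are finite, so their $\lim^1$ is trivial. By the Milnor sequence, $b\Pi\varphi$ is not null-homotopic on some $X_i$.

Choose a compact manifold with boundary which is homotopy equivalent to $X_i$, and let $M$ be its double. Folding gives a map $M\to X_i$ with a homotopy section. Therefore the composite $M\to X_i\to N$ is homotopic to a $C^s$ map $f$ of rank at most $3$ for which $bf$ is not null-homotopic. If $f$ were homotopic to a non-surjective map, then after an isotopy of $N$ that map would miss the ball defining $b$, and $bf$ would be null-homotopic. Hence $f$ is essential.
\end{proof}

We next recall the classes $\alpha_t$. Let $p$ be an odd prime, $d=2p-2$ and $V^c=\Sp^{c-1}\cup_pe^c$. There is a map $v:V^{3+d}\to V^3$ which induces an isomorphism in $K$-theory \cite{Adams,CohenNeisendorfer}. We use the same letter for its suspensions, and write $v^t:V^{c+td}\to V^c$ for the iterates. Then $\alpha_t$ is the composite
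$$\Sp^{m+td-1}\subset V^{m+td}\xrightarrow{\ v^t\ }V^m\longrightarrow\Sp^m,$$
where the last map collapses the bottom cell. Its complex $e$-invariant is non-zero \cite{Adams}. In particular, $\alpha_t$ is stably non-trivial and has Adams-Novikov filtration exactly one \cite[Chapter 5]{Ravenel}.

Theorem~\ref{intro-thm2}(I) is the special case of the next proposition in which $\beta$ is the collapse $V^m\to\Sp^m$.

\begin{prop}\label{prop:periodic}
Let $N$ be a closed connected manifold, $s\geq1$ and $c\geq3$, and let $\beta:V^c\to N$ be any map. For all sufficiently large $t$, the restriction of $\beta v^t$ to $\Sp^{c+td-1}$ is homotopic to a $C^s$ map of rank at most $4$.
\end{prop}
\begin{proof}
Take $r=4$, so that $W=K(\Z,3)$, and let $F\in\A_1$ be the homotopy fibre of $\varphi:G(K)\to K$. We claim that every based map $V^i\to F$, $i\geq3$, becomes null-homotopic after precomposition with some $v^t$.

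Applying Lemma~\ref{lma:covers}(ii) twice, we have $F_1=F\la5\ra\in\A_3$. The fibration
$$\Omega^3F_1\longrightarrow\Map_*(V^3,F_1)\longrightarrow\Omega^2F_1$$
then shows that $\Map_*(V^3,F_1)\in\A_0$. Consider the mapping telescope $Z$ of
$$\Map_*(V^3,F_1)\xrightarrow{\ v^*\ }\Map_*(V^{3+d},F_1)\xrightarrow{\ v^*\ }\cdots.$$
It is the infinite loop space of a spectrum which is local with respect to the stable mapping telescope $T(1)$ of $v$; see \cite[Theorem 4.2]{Kuhn}. The spectrum $T(1)$ has the same acyclic spectra as mod $p$ $K$-theory \cite{Miller1981,Bousfield1979}, and the reduced mod $p$ $K$-homology of $K(\Z,3)$ vanishes \cite{AndersonHodgkin}. Hence $Z$ is $W$-null, and the inclusion $\Map_*(V^3,F_1)\to Z$ is null-homotopic.

On homotopy groups, this says that the claim holds for $F_1$. It then holds for $F$, since a map $V^i\to F$ lifts to $F_1$ when $i\geq7$.

Now regard $\beta$ as a map to $K$. Replacing it by $\beta v$, we may assume that $c\geq4$. The obstruction to lifting $\beta$ to $G(K)$ up to homotopy is the composite $\partial\beta:V^{c-1}\to\Omega K\to F$. The obstruction for $\beta v^t$ is $(\partial\beta)v^t$, which vanishes for large $t$ by the claim. Thus $\beta v^t$ factors through $\Pi\varphi$, and so does its restriction to the sphere.
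\end{proof}

We turn to the lower bounds, which both follow from the next lemma. For $r\geq2$, let $\Gamma$ be a countable CW abelian group of type $K(\Z,r-1)$, and let $\iota:\Sp^r\to\Sigma\Gamma$ generate $\pi_r(\Sigma\Gamma)=\Z$. For $r=2$ we take $\Gamma=\Sp^1$, so that $\iota$ is the identity of $\Sp^2$. For $r=3$, $\iota$ is the inclusion $\Sp^3\subset\Sigma\CP^\infty$ up to homotopy.

\begin{lma}\label{lma:extension}
Let $M$ be a closed manifold and let $u:M\to\R^{r+1}$ be a Lipschitz map of rank at most $r$. Let $Y$ be a subcomplex of a smooth triangulation of $M$ on which $u\neq0$. Then $\iota\circ(u/|u|):Y\to\Sigma\Gamma$ extends continuously to $M$.
\end{lma}
\begin{proof}
After rescaling, we may assume that $u(Y)\subset Z=\{|z|\geq1\}$.

Let $\psi$ parametrize a smooth $(r+1)$-simplex in a chart of $M$. By Fubini's theorem, the Jacobian of $u(\psi+w)$ vanishes almost everywhere, for almost every small vector $w$. Jacobians converge weakly along uniformly convergent sequences with bounded Lipschitz constants. Letting $w\to0$, we see that the Jacobian of $u\psi$ vanishes almost everywhere. By the area formula, the image of $u\psi$ has measure zero.

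Consequently, for almost every $y$ in the open unit ball, the open set $U_y=M\setminus u^{-1}(y)$ contains the $(r+1)$-skeleta of all iterated barycentric subdivisions of $M$. We call such a point $y$ good. Simplicial approximation in a sufficiently fine subdivision shows that $H_i(M,U_y)=0$ for $i\leq r+1$. Thus
\begin{equation}\label{eqn:restriction}
H^r(M;\Z)\longrightarrow H^r(U_y;\Z)\quad\text{is an isomorphism.}
\end{equation}

Principal $\Gamma$-bundles are classified by $H^r(\,\cdot\,;\Z)$. Let $E$ and $E_y$ be the bundles over $Z$ and $\R^{r+1}\setminus\{y\}$ given by the standard generators, and fix an identification $E_y|_Z=E$. By \eqref{eqn:restriction}, for good $y$ the bundle $u^*E_y$ extends from $U_y$ to a bundle $\hat E_y$ on $M$.

Each $\hat E_y$ extends the same bundle $u^*E$ on $Y$. Up to isomorphisms which are the identity over $Y$, such extensions are classified by the countable group $H^r(M,Y;\Z)$. There are uncountably many good points. Hence we can find good points $y\neq y'$ and an identification $\hat E_y=\hat E_{y'}$ which is the identity over $Y$.

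Choose disjoint closed rays $R,R'$ starting at $y,y'$. Their complements are contractible, so $E_y$ has a section $\xi$ outside $R$, and $E_{y'}$ has a section $\xi'$ outside $R'$. Define $\Gamma$-valued functions by
$$\xi'=\xi\cdot\gamma\ \text{ on }Z\setminus(R\cup R'),\qquad u^*\xi'=u^*\xi\cdot\hat\gamma\ \text{ on }M\setminus u^{-1}(R\cup R').$$
Then $\hat\gamma=\gamma u$ at the points of $Y$ where it is defined. Let $\chi:\R^{r+1}\to[0,1]$ be continuous, equal to $0$ near $R$ and to $1$ near $R'$. Using the unreduced suspension, we obtain continuous maps
$$\theta=[\chi,\gamma]:Z\to\Sigma\Gamma,\qquad\hat\theta=[\chi u,\hat\gamma]:M\to\Sigma\Gamma,$$
with $\hat\theta=\theta u$ on $Y$.

The bundle on $\Sigma\Gamma$ whose clutching function is the identity pulls back under $\theta$ to $E$. Since $E$ generates $H^r(Z;\Z)$, the restriction of $\theta$ to $\Sp^r$ generates $\pi_r(\Sigma\Gamma)$. After reversing the suspension coordinate if necessary, $\theta$ is homotopic to $z\mapsto\iota(z/|z|)$. The homotopy extension property finishes the proof.
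\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro-main}(I)]
Let $f:M\to N$ be Lipschitz of rank at most $2$. Choose a chart $\R^m\subset N$, and a smooth map $\pi:N\to\R^3$ which is given by the first three coordinates on $\{|z|\leq2\}$. Put $u=\pi f$. In a fine triangulation, choose a subcomplex $Y$ with $\{|u|\geq\frac14\}\subset Y\subset\{u\neq0\}$.

By Lemma~\ref{lma:extension} with $r=2$, the map $u/|u|$ extends from $Y$ to $\nu:M\to\Sp^2$. The map $u'=\max\{|u|,\frac14\}\,\nu$ has no zeros, and $|u'-u|\leq\frac12$. Let $\zeta$ be a cut-off function which equals $1$ on $\{|z|\leq1\}$ and is supported in $\{|z|<2\}$. Define
$$f_t=f+t\,\zeta(f)\,(u'-u,0)$$
where $f$ lies in the chart, and $f_t=f$ elsewhere. Where $|f|\leq1$, the first three coordinates of $f_1$ are $u'\neq0$. Where $|f|>1$, we have $|f_1|>\frac12$. Thus $f_1$ omits the origin of the chart.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro-thm2}(II)]
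Let $m\geq8$, and let $f:\Sp^n\to\Sp^m$ be Lipschitz of rank at most $3$. Let $I$ be the fibre of the unit map from the sphere spectrum to the complex cobordism spectrum $MU$. We show that $f$ lifts stably to $\Sigma^m I\wedge I$. By definition, this means that $f$ has Adams-Novikov filtration at least two, so $f$ cannot represent $\alpha_t$.

In a chart of $\Sp^m$, consider the box $D=D^4\times D^4\times D^{m-8}$. Extend its first two projections to smooth maps $\pi_1,\pi_2:\Sp^m\to\R^4$, and put $u_i=\pi_if$. Choose subcomplexes $Y_i$ with $\{|u_i|\geq1\}\subset Y_i\subset\{|u_i|\geq\frac12\}$. Then $u_i$ induces a map
$$\theta_i:\Sp^n/Y_i\longrightarrow\R^4/\{|z|\geq\tfrac12\}=\Sp^4.$$
Since $\R^4$ is contractible, $\theta_i$ is homotopic to the connecting map $\Sp^n/Y_i\to\Sigma Y_i$ followed by $\Sigma(u_i/|u_i|)$. By Lemma~\ref{lma:extension} with $r=3$, its composite with $\Sigma\iota:\Sp^4\to\Sigma^2\CP^\infty$ is null-homotopic. The unit $\Sp^4\to\Sigma^4MU$ factors stably through $\Sigma\iota$, because $\CP^\infty\simeq MU(1)$. Hence $\theta_i$ lifts stably to $\Sigma^4I$.

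Define
$$\Delta:\Sp^n\longrightarrow(\Sp^n/Y_1)\wedge(\Sp^n/Y_2)\wedge(D^{m-8}/\partial D^{m-8})$$
as follows. A point $x\in f^{-1}(D)$ is sent to $x\wedge x\wedge f_3(x)$, where $f_3(x)$ is the third component of $f(x)$. All other points are sent to the base point. This map is continuous, since it sends $f^{-1}(\partial D)$ to the base point. The composite $(\theta_1\wedge\theta_2\wedge\mathrm{id})\Delta$ is $f$ followed by a collapse map of degree one. The smash product of the lifts of $\theta_1$ and $\theta_2$ therefore gives the required lift of $f$.
\end{proof}

Finally, we record what the theorems say about $C^\infty$ maps. Under a bound on the first derivative, small $3$-dilation forces a map to be inessential. For the $4$-dilation this fails even under a bound on any fixed number of derivatives.

\begin{cor}
Let $N^m$ be a closed connected Riemannian manifold with $m\geq3$.
\begin{enumerate}
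\item[(I)] For every closed Riemannian manifold $M$ and every $C>0$, there is $\varepsilon>0$ such that no smooth map $f:M\to N$ with $|df|\leq C$ and $\int_M|\Lambda^3df|\leq\varepsilon$ is essential.
\item[(II)] For every $s\geq1$, there are a closed Riemannian manifold $M$ and essential smooth maps $f_i:M\to N$, bounded in $C^s$, with $\|\Lambda^4df_i\|_\infty\to0$. If $N=\Sp^m$ and $\Lambda^4$ is replaced by $\Lambda^5$, then $M$ can be taken to be a round sphere.
\end{enumerate}
\end{cor}
\begin{proof}
If (I) fails, there are essential maps $f_i$ with $|df_i|\leq C$ and $\int_M|\Lambda^3df_i|\to0$. A subsequence converges uniformly to an essential Lipschitz map. By the weak continuity of minors, the limit has rank at most $2$, which contradicts Theorem~\ref{intro-main}(I). For (II), approximate the maps of Theorem~\ref{intro-main}(II) and Theorem~\ref{intro-thm2}(I) in $C^s$ by smooth maps.
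\end{proof}

\end{document}
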